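\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\E}{\mathbb E}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\title{\bf Matrix elements of $SU(n)$ in Gelfand--Tsetlin bases\\
as an efficient quantum Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\hrule
\begin{abstract}
We construct quantum circuits for the Fourier transform on $SU(n)$ in the Gelfand--Tsetlin basis. For highest weights up to $N$ and error $\varepsilon$, their size is polynomial in $n$, $\log N$ and $\log(1/\varepsilon)$. Circuits of the same size follow for every irreducible representation of $SU(n)$; they were previously known for the totally symmetric ones. The proof uses planar rotations in the various embeddings of $sl_2$ in $sl_n$. An estimate on Krawtchouk polynomials, together with the relation between the Casimir elements of these embeddings, shows that polylogarithmically many rotations bring any vector coherently to the highest weight. This reduces the transform to the preparation of certain products of minors, which is done by annealing their exponents.
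\end{abstract}
\hrule

\section{Introduction}

Consider a function on $SU(n)$ which involves only representations with highest weight at most $N$. It can be described by its values on a grid, or by its coefficients on the matrix elements of these representations. Each description fits in $\poly(n,\log N)$ qubits, and the Fourier transform passes from one to the other.

Our aim is to carry out this passage with a number of gates that is also polynomial in $n$ and $\log N$. Theorem \ref{th:main} does so for all $n$, with polylogarithmic dependence on the error. As a consequence, any element of $SU(n)$ can be applied in any irreducible representation, in the Gelfand--Tsetlin basis, at the same cost (Corollary \ref{co:irreps}).

\subsection*{On quantum Fourier transforms and representations of $SU(n)$}

Efficient quantum Fourier transforms are known for abelian groups \cite{Kitaev}, for symmetric groups \cite{Beals} and for several other families of finite groups \cite{MRR,Toolbox}. For $SU(n)$, the transform exchanges the magnetic and electric bases of a link in lattice gauge theory \cite{KS}. Its truncation to low spins is used as a primitive for $SU(2)$ in \cite{Bradshaw}.

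The related problem of implementing large representations was raised for $SU(2)$ by Zalka \cite{Zalka}. Jordan \cite{Jordan} treated unitary groups at a cost polynomial in the highest weight itself. Circuits based on the Schur transform \cite{BCH} add boxes one at a time, so their cost is polynomial in $N$ as well. Iyer, Jain, Jordan and Somma \cite{IJJS} recently reached a cost polynomial in $\log N$ for the totally symmetric representations, using oscillators and a quantum Hermite transform. Transforms attached to other univariate orthogonal polynomials are studied in \cite{PSHC}, where the Hahn transform uses a number of qubits linear in the spin.

To our knowledge, for $n\geq3$ no circuit of size polynomial in $\log N$ has appeared, either for general irreducible representations or for the Fourier transform. Outside the symmetric case, the matrix elements are multivariate functions for which the univariate methods do not suffice.

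\subsection*{On planar rotations and the embeddings of $sl_2$}

These functions were computed for $SO(3)$ in $sl_3$ representations by Cramp\'e, Gaboriaud, Poulain d'Andecy and Vinet \cite{CGPV}. Their idea is to use planar rotations only, and to move between the embeddings of $sl_2$. A planar rotation is governed by Krawtchouk polynomials and a change of embedding by Racah polynomials. They also use the fact that the Casimir elements of the three embeddings add up to the quadratic Casimir element of $sl_3$, modulo Cartan elements.

We turn this idea into an algorithm which never evaluates a matrix element. The Casimir relation says that the distance to the highest weight is the sum of the distances seen by the embeddings of $sl_2$. The Krawtchouk polynomials show that one planar rotation can remove a fixed fraction of any one of these. Changing the embedding at random then gives geometric convergence. The procedure is reversible and leaves a record of the initial vector which is the same in every realization of the representation. Vectors can therefore be carried from one realization to another through their records.

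Several ingredients come from elsewhere. The convergence argument is a quantum form of Jacobi's eigenvalue method, whose Lie-algebraic version is in \cite{Wildberger}. Reaching coherent states by repeated measurements was studied in \cite{Shojaee}. Our elementary step resembles those of \cite{Temme,DCL}. State preparation along a path of overlapping states goes back to \cite{AT,WA}. Rotating a grid by shears and erasing labels by phase estimation are as in \cite{Zalka,Kitaev}, and the recursion along a chain of subgroups is in the spirit of \cite{Beals,MRR}.

\subsection*{Outline}

Section \ref{sec:gt} fixes the notation. Section \ref{sec:problem} defines the grid and reduces the problem to circuits acting on $L^2$ spaces. Planar rotations are studied in Section \ref{sec:kraw} and combined in Section \ref{sec:raise}. The products of minors are prepared in Section \ref{sec:minors}. The Fourier transform is assembled in Section \ref{sec:main}, and Section \ref{sec:examples} gives some applications.

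\section{The group $SU(k)$ and its Gelfand--Tsetlin basis}\label{sec:gt}

Throughout, $2\leq k\leq n$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

\paragraph{Representations.}
Let $E_{ab}$ be the matrix units of $gl_k$. For integers $\lambda_1\geq\dots\geq\lambda_k$, let $(\pi_\lambda,V_\lambda)$ be the irreducible representation with highest weight $\lambda$, and $d_\lambda$ its dimension. Its restriction to $SU(k)$ depends only on $\lambda$ modulo $(1,\dots,1)$, which we call its \emph{type}. Weights of $SU(k)$ are understood in the same way.

A Gelfand--Tsetlin (GT) pattern $P$ is an array of interlacing integer rows $(\lambda_{r1},\dots,\lambda_{rr})$, $1\leq r\leq k$, with top row $\lambda$. Put $l_{ri}=\lambda_{ri}-i+1$. By \cite[Theorem 2.3 and Proposition 2.4]{Molev}, $V_\lambda$ has an orthogonal basis $\xi_P$ in which the generators act by real matrices, with
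\begin{align}
E_{r,r+1}\,\xi_P&=-\sum_{i=1}^r\frac{\prod_{j\leq r+1}(l_{ri}-l_{r+1,j})}{\prod_{j\leq r,\,j\neq i}(l_{ri}-l_{rj})}\;\xi_{P+\delta_{ri}}\,,\label{eq:act}\\
\|\xi_P\|^2&=\prod_{r=2}^k\ \prod_{i\leq j<r}\frac{(l_{ri}-l_{r-1,j})!}{(l_{r-1,i}-l_{r-1,j})!}\prod_{i<j\leq r}\frac{(l_{ri}-l_{rj}-1)!}{(l_{r-1,i}-l_{rj}-1)!}\,.\label{eq:norm}
\end{align}
Here $P+\delta_{ri}$ has the entry $\lambda_{ri}$ increased by one, and invalid patterns are omitted.

We set $e_P=\xi_P/\|\xi_P\|$ and write $e_\lambda$ for the highest weight vector. If $P'$ is a pattern with top row $\mu$ interlacing $\lambda$, then $e_{P'}\mapsto e_{(\lambda,P')}$ is a $gl_{k-1}$-equivariant isometry $V_\mu\to V_\lambda$. The image of $e_\mu$ is denoted $e_{\lambda,\mu}$.

\paragraph{Casimir elements.}
For a weight $w$ with mean $\bar w$, put
\[
\Phi(w)=\sum_a(w_a-\bar w)^2+\sum_{a<b}(w_a-w_b)\,.
\]
The quadratic Casimir element of $sl_k$ acts on $V_\lambda$ by $\Phi(\lambda)$. Ordering its factors gives
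\begin{equation}\label{eq:casimir}
\Phi(\lambda)-\Phi(w)=2\sum_{a<b}E_{ba}E_{ab}\qquad\text{on the weight space $w$ of }V_\lambda\,.
\end{equation}
The left side is an integer. It is nonnegative and vanishes only for $w=\lambda$. Each $E_{ba}E_{ab}$ is, up to Cartan elements, the Casimir element of the embedding of $sl_2$ on the indices $a,b$.

\paragraph{The regular representation.}
We use normalized Haar measure and the Riemannian metric given by the Frobenius norm. The group acts on $L^2(SU(k))$ in two commuting ways,
\[
(\cL_hf)(g)=f(h^{T}g)\,,\qquad(\cR_hf)(g)=f(gh)\,.
\]
Since $\pi_\lambda(h^T)=\pi_\lambda(h)^T$ in the basis $e_P$, the Peter--Weyl theorem reads
\[
L^2(SU(k))=\bigoplus_{\lambda_k=0}V_\lambda\otimes V_\lambda\,,\qquad e_P\otimes e_Q=\sqrt{d_\lambda}\;\pi_\lambda(\cdot)_{PQ}\,.
\]
Here $\cL$ acts on the first factor and $\cR$ on the second.

Let $\mathcal H_K$ be the sum of the terms with $\lambda_1\leq K$. The Laplacian has eigenvalue $\Phi(\lambda)\geq\lambda_1$ on $V_\lambda\otimes V_\lambda$. Hence a Lipschitz function satisfies
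\begin{equation}\label{eq:tail}
\operatorname{dist}(f,\mathcal H_K)\leq \operatorname{Lip}(f)/\sqrt K\,.
\end{equation}

The \emph{elementary rotations} are the matrices
\[
R_{ab}(\theta)=\exp\big(\tfrac\theta2(E_{ba}-E_{ab})\big)\,,\qquad D_{ab}(\theta)=\exp\big(i\theta(E_{aa}-E_{bb})\big)\,.
\]

\section{The general problem: grids and ideal circuits}\label{sec:problem}

Fix $n\geq2$, $N\geq2$ and $0<\varepsilon<\frac12$. The symbol $\poly$ alone means a polynomial in $n$, $\log N$ and $\log(1/\varepsilon)$. A circuit is \emph{efficient} if it has size $\poly$ and can be written down in classical time $\poly$. Integers, and thus patterns, are stored in binary.

\paragraph{The grid.}
Let $R$ and $1/\sigma$ be powers of two. The grid consists of the complex $k\times k$ matrices $z$ whose entries have real and imaginary parts in $\sigma\mathbb Z\cap[-R,R)$. If $u_z$ is the unitary polar factor of $z$, put
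\[
g_z=(\det u_z)^{-1/k}\,u_z\in SU(k)\,,\qquad \omega(z)=(\sigma^2/\pi)^{k^2/2}\,e^{-\|z\|^2/2}\,.
\]
We take the principal root, and $g_z=1$ for singular $z$. The node $g_z$ is computable in time polynomial in the length of $z$ and in the number of bits required. A function $f$ is stored as
\begin{equation}\label{eq:sample}
Sf=\sum_z\omega(z)\,f(g_z)\,\ket z\,.
\end{equation}
We write $\|f\|_*=\sup|f|+\operatorname{Lip}(f)$.

\begin{lemm}\label{le:grid}
Given $0<\eta<\frac12$, one can choose $R$ and $1/\sigma$ polynomial in $n$ and $1/\eta$ such that, whenever $\|f\|_*,\|f'\|_*\leq1$,
\[
|\langle Sf,Sf'\rangle-\langle f,f'\rangle|\leq\eta\,.
\]
Moreover, circuits of size $\poly(n,\log(1/\eta))$ prepare $S1$ and, given an elementary rotation $h$, map $Sf$ to $S\cL_hf$ or to $S\cR_hf$, all with error at most $\eta$.
\end{lemm}

\begin{proof}
For a standard complex Gaussian matrix $z$, the node $g_z$ is Haar distributed, because $g_{hz}=hg_z$ and $g_{zh}=g_zh$ for $h\in SU(k)$. Call $z$ good if $\|z\|\leq R/10$, its least singular value is at least $\tau$, and $\arg\det z$ is at distance at least $\tau$ from $\pi$. The argument is uniform, and the least singular value is below $\tau$ with probability at most $k\tau^2$ \cite{Edelman}. So $z$ is bad with probability $O(n\tau)$ once $R$ is a large enough polynomial in $n$ and $1/\tau$.

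If $z$ is good and $\|z'-z\|\leq\rho$, with $\rho$ small compared with $\tau^2/\poly(n)$ and $1/R$, then
\begin{equation}\label{eq:local}
\|g_{z'}-g_z\|\leq\poly(n)\,\rho/\tau\,,\qquad \omega(z')/\omega(z)=1+O(R\rho)\,.
\end{equation}
Take $\tau=\eta^2/\poly(n)$, and then $\sigma$ small. Comparing each grid point with its cell proves the first claim. It also shows that the bad grid points have total weight $\sum\omega(z)^2=O(n\tau)$.

The vector $S1$ is a product of one-dimensional discrete Gaussians, which are prepared in \cite{KW}.

The map $z\mapsto h^Tz$ rotates $2k$ disjoint pairs of real coordinates. Each such rotation is a product of boundedly many shears with slopes at most one. A shear, rounded to the mesh and reduced modulo $2R$, is a permutation of the grid computable in place. We obtain a permutation $\Pi$ with $\|\Pi z-h^Tz\|\leq\poly(n)\sigma$ for good $z$. Replace the amplitude at $z$ by the amplitude at $\Pi z$. By \eqref{eq:local}, the result is close to $S\cL_hf$ on the good points, and these carry all but $O(n\tau)$ of the weight $\sum\omega(\Pi z)^2$. The bad points thus contribute $O(\sqrt{n\tau})$ to the error. The case of $\cR_h$ is identical.
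\end{proof}

\paragraph{Ideal circuits.}
An ideal circuit acts on qubits and on one register $L^2(SU(k))$ for each $k\leq n$. These registers start in the constant function $1$. The gates are:
\begin{enumerate}
\item[(a)] one-qubit and two-qubit gates;
\item[(b)] $\cL_h$ and $\cR_h$, for an elementary rotation $h$ determined by the qubits;
\item[(c)] a unitary on one qubit, whose entries depend on the other qubits and on $g\in SU(k)$. The entries must be computable in polynomial time and have Lipschitz constant $2^{\poly}$ in $g$.
\end{enumerate}
We extend $S$ to the product of the groups by using the product grid.

\begin{lemm}\label{le:sim}
Suppose that an efficient ideal circuit maps each input $\ket y\otimes1$ to within $\varepsilon$ of $\sum_a\ket a\otimes f_{y,a}$, where $\sum_a\|f_{y,a}\|_*\leq2^{\poly}$. Then, for a grid with $\poly$ bits, an efficient ordinary circuit maps $\ket y\ket0$ to within $2\varepsilon$ of $\sum_a\ket a\otimes Sf_{y,a}$.
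\end{lemm}

\begin{proof}
Write the ideal state at any time as $\sum_a\ket a\otimes f_a$. Each gate multiplies $\sum_a\|f_a\|_*$ by at most $2^{\poly}$. This sum is therefore bounded throughout by some $B=2^{\poly}$, which does not depend on the grid.

Apply Lemma \ref{le:grid} with $\eta=\varepsilon^2/(B^2\,2^{\poly})$. Gates (a) commute with $S$. Gates (c) are applied on the grid by computing and uncomputing $g_z$. Each gate (b) adds an error at most $B\eta$. Finally, $S$ preserves the norm of the difference between the output and the target up to the accuracy of Lemma \ref{le:grid}.
\end{proof}

All our costs are polynomial in $\log(1/\varepsilon)$, and there are only $2^{\poly}$ basis inputs. An error bound on basis inputs therefore yields one in operator norm, after replacing $\varepsilon$ by $\varepsilon/2^{\poly}$. For the same reason, a polynomial number of subroutines can be composed.

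\paragraph{Two standard tools.}
We use the following results of \cite[Theorems 27 and 58]{GSLW}. The angles they require are computable in polynomial time \cite{Haah}.
\begin{itemize}
\item \emph{Hamiltonian simulation.} If a Hermitian operator $H$ is, up to a constant factor, a block of a unitary $U$, then $e^{-iH}$ is implemented to error $\varepsilon$ with $O(\log(1/\varepsilon))$ controlled uses of $U^{\pm1}$ and additional qubit gates.
\item \emph{Fixed-point amplification.} If $\psi,\psi'$ are unit vectors and $\langle\psi',U\psi\rangle$ is real and at least $\gamma>0$, then $\psi$ is mapped to within $\varepsilon$ of $\psi'$ with $O(\gamma^{-1}\log(1/\varepsilon))$ uses of $U^{\pm1}$, of one-qubit gates on an ancilla, and of NOT gates on this ancilla controlled by the projectors on $\psi$ and $\psi'$. The state stays in the planes spanned by $\psi,U^{-1}\psi'$ and by $U\psi,\psi'$.
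\end{itemize}

\section{Planar rotations and the Krawtchouk polynomials}\label{sec:kraw}

Fix one embedding of $sl_2$, with
\[
J_z=\tfrac12(E_{aa}-E_{bb})\,,\quad J_x=\tfrac12(E_{ab}+E_{ba})\,,\quad J_y=\tfrac1{2i}(E_{ab}-E_{ba})\,.
\]
In a multiplet of spin $j$ with basis $\ket m$, one has $E_{ba}E_{ab}\ket m=(j-m)(j+m+1)\ket m$. The rotation $R_{ab}(\theta)=e^{-i\theta J_y}$ sends $m$ to $m'$ with probability
\[
p_\theta(m,m')=\binom{2j}{j+m}\binom{2j}{j+m'}\,p^{2j+m+m'}(1-p)^{-m-m'}\,K_{j+m}(j+m';p,2j)^2\,,
\]
where $p=\sin^2(\theta/2)$ and $K$ is the Krawtchouk polynomial \cite[Section 4]{CGPV}. We need only the recurrence relation. It says that $p_\theta(m,\cdot)$ is the law of the tridiagonal operator $\cos\theta\,J_z+\sin\theta\,J_x$ in the state $\ket m$.

For a cutoff $K\geq2$ and a large absolute constant $s_0$, let
\[
\Theta_K=\{\pi\}\cup\{2^{-s},\ \pi-2^{-s}\ :\ 0\leq s\leq\log_2K+s_0\}\,.
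\]

\begin{prop}\label{pr:kraw}
For every $j\leq K$ and every $m$, there is $\theta\in\Theta_K$ such that
\begin{equation}\label{eq:gain}
\sum_{m'\geq|m|}p_\theta(m,m')\,(m'-m)(m'+m+1)\ \geq\ c\,(j-m)(j+m+1)\,.
\end{equation}
\end{prop}

\begin{proof}
The case $m=j$ is trivial. Suppose first that $0\leq m<j$. Put $q=j-m$, $\nu=\sqrt{qj}$ and $X=m'-m$. We claim that some $\theta=2^{-s}\in\Theta_K$ gives
\begin{equation}\label{eq:plus}
\E X_+\geq cq\,.
\end{equation}
The entry of $2J_x$ between $m+l$ and $m+l+1$ is $\sqrt{(q-l)(j+m+l+1)}$. It is at least $\nu$ for $l=0$, and at most $4\nu$ for $-2\leq l\leq1$. The entries of $2J_y$ have the same moduli. Let $\eta$ be a small absolute constant, fixed below.

\emph{Case $q\geq1/\eta$.} Choose $\theta$ with $\eta\sqrt{q/j}\leq\theta\leq2\eta\sqrt{q/j}$, so that $\eta q\leq\theta\nu\leq2\eta q$. The variable $X$ has the law of $Y=\cos\theta\,J_z+\sin\theta\,J_x-m$. The diagonal entry of $Y$ at $m+l$ is $l\cos\theta-m(1-\cos\theta)$, of modulus at most $3\eta q$ for $|l|\leq1$. Hence
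\[
\E X^2=\|Y\ket m\|^2\geq c\,\eta^2q^2\,,\qquad(\E X^4)^{1/2}=\|Y^2\ket m\|\leq C\eta^2q^2\,,
\]
with constants independent of $\eta$. H\"older's inequality gives
\[
\E|X|\geq(\E X^2)^{3/2}/(\E X^4)^{1/2}\geq c\,\eta q\,.
\]
On the other hand $\E X=-m(1-\cos\theta)\geq-2\eta^2q$. Since $2\E X_+=\E|X|+\E X$, a small enough $\eta$ gives \eqref{eq:plus}.

\emph{Case $q<1/\eta$.} Choose $\theta$ with $\frac1{64}\leq\theta\nu\leq\frac1{32}$. Taylor's formula and $\|J_y^2\ket m\|\leq16\nu^2$ give
\[
|\bra{m+1}e^{-i\theta J_y}\ket m|\geq\tfrac12\theta\nu-8\theta^2\nu^2\geq\tfrac1{256}\,.
\]
So $\E X_+\geq c\geq c\,\eta q$, which proves \eqref{eq:plus} again.

The left side of \eqref{eq:gain} is $\E[X_+^2+(2m+1)X_+]$. By \eqref{eq:plus} and Jensen's inequality it is at least $cq(q+2m+1)$, as required.

Now let $m<0$. We have $p_{\pi-\theta}(m,m')=p_\theta(|m|,m')$ and, for every $t$,
\[
(t-m)(t+m+1)=(t-|m|)(t+|m|+1)+2|m|\,.
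\]
Use this with $t=m'$ and with $t=j$. The angle $\pi$ gains $2|m|$. A suitable angle $\pi-\theta$ gains $c(j-|m|)(j+|m|+1)$. The better of the two satisfies \eqref{eq:gain}.
\end{proof}

\section{Changing the embedding and reaching the highest weight}\label{sec:raise}

Let $\pi$ be any unitary representation of $SU(k)$. In this section, circuits use only qubit gates and controlled elementary rotations $\pi(h)$. Such a circuit commutes with every intertwiner. It is therefore enough to study it on each $V_\lambda$, and we assume $\lambda_1-\lambda_k\leq K$.

\paragraph{Reading the weight.}
The differences $w_a-w_{a+1}$ are integers in $[-K,K]$. Phase estimation of the rotations $D_{a,a+1}$, modulo a power of two larger than $2K$, writes them exactly in a register. In particular, one can control a gate on any easily computed property of the weight.

\paragraph{One step.}
Let $P_w$ be the projector on the weight $w$. Let $Q_w$ be the projector on the weights $w'$ with $\Phi(w')>\Phi(w)$. A step consists of three operations.
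\begin{enumerate}
\item Write the weight $w$ in a fresh register.
\item Prepare a fresh register in the uniform superposition of the triples $(a,b,\theta)$ with $a<b$ and $\theta\in\Theta_K$.
\item With a fresh qubit in the state $\ket0$, apply $e^{-iH}$, where
\[
H=A\otimes\ket1\bra0+A^*\otimes\ket0\bra1\,,\qquad A=Q_w\,\pi(R_{ab}(\theta))\,P_w\,.
\]
\end{enumerate}
The operator $H$ is, up to a constant factor, a block of a circuit that reads the weight and applies $R_{ab}(\theta)^{\pm1}$ boundedly many times. So Hamiltonian simulation applies.

\begin{lemm}\label{le:step}
Let $O$ be the operator on $V_\lambda$ equal to $\Phi(\lambda)-\Phi(w)$ on the weight space $w$. One exact step multiplies the expectation of $O$ by at most $1-c/(k^2\log K)$, in any state of $V_\lambda$ and of the earlier registers.
\end{lemm}

\begin{proof}
Different values of $(w,a,b,\theta)$ are recorded in orthogonal states, so they can be treated separately. For $v$ of weight $w$, and with $|A|=(A^*A)^{1/2}$,
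\[
e^{-iH}(v\otimes\ket0)=\cos|A|\,v\otimes\ket0-iA\,\frac{\sin|A|}{|A|}\,v\otimes\ket1\,.
\]
The first term still has weight $w$. The expectation of $O$ thus decreases by $\langle v,\Gamma_{ab\theta}v\rangle$, where
\[
\Gamma_{ab\theta}=\frac{\sin|A|}{|A|}\;A^*\big(\Phi-\Phi(w)\big)A\;\frac{\sin|A|}{|A|}\ \geq0\,,
\]
and $\Phi$ also denotes the function of the weight operators.

Decompose $V_\lambda$ into multiplets for the embedding $(a,b)$, each spanned by weight vectors. All the factors above preserve each multiplet, and a multiplet meets the weight space $w$ in at most a line. So $|A|$ and $\Gamma_{ab\theta}$ are scalars on that line. There $m=(w_a-w_b)/2$, and passing from $m$ to $m'$ changes $\Phi$ by
\[
2(m'-m)(m'+m+b-a)\,.
\]
For $m'\geq|m|$ this is at least $2(m'-m)(m'+m+1)\geq0$. Since $|A|\leq1$, we have $\sin|A|/|A|\geq\sin1$. Proposition \ref{pr:kraw} then gives
\[
\sum_{\theta\in\Theta_K}\Gamma_{ab\theta}\geq c\,E_{ba}E_{ab}
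\]
on the weight space $w$. We now sum over the embeddings. By \eqref{eq:casimir}, $\sum_{a<b}\sum_\theta\Gamma_{ab\theta}\geq c\,O$. There are $O(k^2\log K)$ triples, and the lemma follows.
\end{proof}

Repeating the step gives the main tool of the paper.

\begin{prop}\label{pr:raise}
There are a circuit $C_k$ of size $\poly(k,\log K,\log(1/\varepsilon))$ and linear maps $r_\lambda$ from $V_\lambda$ to its ancilla qubits with the following property. For every representation of $SU(k)$, every $\lambda$ with $\lambda_1-\lambda_k\leq K$, and every isometric intertwiner $\iota$ from $V_\lambda$ into this representation,
\begin{equation}\label{eq:raise}
\big\|C_k(\iota v\otimes\ket0)-\iota e_\lambda\otimes r_\lambda(v)\big\|\leq\varepsilon\|v\|\,.
\end{equation}
The \emph{record} $r_\lambda(v)$ depends neither on the ambient representation nor on $\iota$.
\end{prop}

\begin{proof}
We have $O\geq1$ on the orthogonal complement of $e_\lambda$, and $\|O\|\leq Ck^2K^2$. Let $C_k$ consist of $T=\lceil Ck^2\log K\,\log(kK/\varepsilon)\rceil$ steps, each simulated to error $\varepsilon/2T$. By Lemma \ref{le:step}, the component of $C_k(v\otimes\ket0)$ orthogonal to $e_\lambda$ has norm at most $\varepsilon\|v\|$. Define $r_\lambda(v)$ as the component along $e_\lambda$, computed in $V_\lambda$ itself. Since $C_k$ commutes with $\iota$, we obtain \eqref{eq:raise}.
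\end{proof}

\begin{coro}\label{co:type}
On the sum of the isotypic components with $\lambda_1-\lambda_k\leq K$, the type can be written in a register without otherwise changing the state. The error is at most $2\varepsilon$, and the size is $\poly(k,\log K,\log(1/\varepsilon))$.
\end{coro}

\begin{proof}
Apply $C_k$, read the weight, and apply $C_k^{-1}$.
\end{proof}

For $k=1$ we take $C_1$ to be the identity, with an empty record.

\section{Products of minors and their preparation}\label{sec:minors}

Proposition \ref{pr:raise} can be run backwards as soon as a highest weight vector is available. The vectors we shall need are $e_{\lambda,\mu}\otimes e_\lambda\in L^2(SU(k))$.

\paragraph{An explicit formula.}
For $1\leq i<k$, let $\Delta_i(g)$ and $\Delta_i'(g)$ be the minors of $g$ on the columns $1,\dots,i$, with rows $1,\dots,i$ and $1,\dots,i-1,k$ respectively. Up to a common shift, interlacing pairs $(\lambda,\mu)$ correspond to vectors $x=(\alpha,\beta)\in\mathbb Z_{\geq0}^{2k-2}$ through
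\[
\alpha_i=\mu_i-\lambda_{i+1}\,,\qquad\beta_i=\lambda_i-\mu_i\,.
\]
Put
\[
\varphi_x=\prod_{i<k}\Delta_i^{\alpha_i}\,\Delta_i'^{\,\beta_i}\,,\qquad Z(x)=\|\varphi_x\|^2\,,\qquad\hat\varphi_x=\varphi_x/\|\varphi_x\|\,.
\]
These polynomials and their norms are classical \cite{NM}. We derive what we need in order to fix the signs.

\begin{lemm}\label{le:norm}
One has $\hat\varphi_x=e_{\lambda,\mu}\otimes e_\lambda$. With $u_{ij}=j-i+1+\sum_{l=i}^j(\alpha_l+\beta_l)$,
\begin{equation}\label{eq:Z}
Z(x)=\prod_{1\leq i\leq j<k}\frac{j-i+1}{u_{ij}}\cdot\frac{\Gamma(u_{ij}-\alpha_j)\,\Gamma(u_{ij}-\beta_i)}{\Gamma(u_{ij}-\alpha_j-\beta_i)\,\Gamma(u_{ij})}\,.
\end{equation}
\end{lemm}

\begin{proof}
Under $\cR$, the function $\varphi_x$ is a highest weight vector of weight $\lambda$. Under $\cL$, it is a $gl_{k-1}$-highest weight vector of weight $\mu$. So $\varphi_x(g)=\kappa(\mu)\langle\xi_{\lambda,\mu},\pi_\lambda(g)e_\lambda\rangle$ for some scalar $\kappa(\mu)$, where $\xi_{\lambda,\mu}$ is the GT vector proportional to $e_{\lambda,\mu}$. For $\beta=0$, evaluation at $g=1$ gives $\kappa=1$.

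Let $i$ be the first index with $\beta_i>0$, and let $x'$ correspond to $\mu'=\mu+\delta_i$. Under $\cL$, the generator $E_{ik}$ replaces row $k$ by row $i$, so $E_{ik}\varphi_x=\beta_i\varphi_{x'}$. Next put $l_j=\lambda_j-j$ and $m_j=\mu_j-j$. On $\xi_{\lambda,\mu}$ one has $E_{ik}=E_{i,i+1}\cdots E_{k-1,k}$. By \eqref{eq:act}, the coefficient of $\xi_{\lambda,\mu'}$ in $E_{ik}\xi_{\lambda,\mu}$ is
\[
-\frac{\prod_{j\leq k}(m_i-l_j)}{\prod_{j<k,\,j\neq i}(m_i-m_j)}\prod_{i<j<k}(m_i-m_j)=\beta_i\prod_{j>i}(m_i-l_j)\,,
\]
because $m_j=l_j$ for $j<i$. Hence $\kappa(\mu')=\kappa(\mu)\prod_{j>i}(m_i-l_j)$, and therefore
\[
\kappa(\mu)=\prod_{i<j\leq k}\frac{(m_i-l_j-1)!}{(l_i-l_j-1)!}>0\,.
\]
This proves the first claim. For the second, $Z(x)=\kappa(\mu)^2\|\xi_{\lambda,\mu}\|^2/d_\lambda$. Insert \eqref{eq:norm}, in which only $r=k$ contributes, and Weyl's formula $d_\lambda=\prod u_{ij}/(j-i+1)$.
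\end{proof}

\paragraph{A path of exponents.}
The functions $\hat\varphi_x$ are mutually orthogonal, but their moduli can have large overlaps.

\begin{lemm}\label{le:path}
Let the entries of $x^*$ have sum at most $N$. One can efficiently compute integer vectors $0=x^0\leq x^1\leq\dots\leq x^L=x^*$, with $L=O(n^7\log N)$, such that
\[
\int|\hat\varphi_{x^t}|\,|\hat\varphi_{x^{t+1}}|\ \geq\ c\,n^{-3/2}\qquad(0\leq t<L)\,.
\]
\end{lemm}

\begin{proof}
Let $F$ be the logarithm of the right side of \eqref{eq:Z}, viewed as a smooth function of real $x\geq0$. For integer vectors $y,\delta\geq0$, the function
\[
G(s)=\log\int|\varphi_y|^2|\varphi_\delta|^{2s}
\]
is convex, and $G(s)=F(y+s\delta)$ for $s=0,1,2$. Convexity gives $G(\frac12)\geq\frac32G(1)-\frac12G(2)$. Hence
\begin{equation}\label{eq:overlap}
\log\int|\hat\varphi_y||\hat\varphi_{y+\delta}|\geq-\tfrac12\big(G(0)-2G(1)+G(2)\big)\geq-\tfrac12\max_{0\leq s\leq2}\frac{d^2}{ds^2}F(y+s\delta)\,.
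\end{equation}
We use that the trigamma function $\psi'$ is convex, with $1/v\leq\psi'(v)\leq1/v+1/v^2$.

\emph{Unit steps.} Let $\delta$ increase $\alpha_p$ by one. Only the factors with $i\leq p\leq j$ vary; write $u=u_{ij}$. If $p<j$, the Gamma functions contribute to the second derivative
\[
\psi'(u-\alpha_j)+\psi'(u-\beta_i)-\psi'(u-\alpha_j-\beta_i)-\psi'(u)\leq0\,,
\]
by convexity. If $p=j$, they contribute $\psi'(u-\beta_i)-\psi'(u)\leq2/(j-i+1)$. The factor $1/u$ contributes $1/u^2\leq1/(j-i+1)^2$, and at most $\ell$ intervals of length $\ell$ contain $p$. The total is at most $3\sum_{\ell\leq n}1/\ell\leq3+3\log n$. The case of $\beta_p$ is symmetric. By \eqref{eq:overlap}, a unit step has overlap at least $cn^{-3/2}$.

\emph{Long steps.} Put $M=n^4$ and $\eta=n^{-6}$. The path passes through the points $\lfloor(1+\eta)^{-e}x^*\rfloor$, as $e$ decreases from $O(\eta^{-1}\log N)$ to $0$. Let $y$ and $y'$ be two consecutive points. Call the coordinate $p$ large if $y_p\geq M$. The other coordinates increase by at most $2$, and we treat them by $O(n)$ unit steps. Before doing so, we move all the large coordinates in a single step $\delta$. Then
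\[
|\delta_p-\eta y_p|\leq2\ \text{ if $p$ is large}\,,\qquad|\delta_p-\eta y_p|\leq\eta M\ \text{ otherwise}\,.
\]
With $\eta_s=\eta/(1+\eta s)$ and $r=(\delta-\eta y)/(1+\eta s)$, we have $\delta=\eta_s(y+s\delta)+r$.

Each argument in \eqref{eq:Z} has the form $v=\ell(y+s\delta)+j-i+1$, where $\ell$ is the sum of some coordinates. Its derivative in $s$ is
\[
\dot v=\eta_sv+\rho\,,\qquad\rho=\ell(r)-\eta_s(j-i+1)\,.
\]
If $\ell$ involves no large coordinate, then $|\rho|\leq3n\eta M$. Otherwise $|\rho|\leq3n\eta M+4n$ and $v\geq M$. In both cases $\rho^2/v\leq Cn^{-2}$, and so
\[
\dot v^2/v^2\leq2\eta^2+2\rho^2/v\leq Cn^{-2}\,.
\]
For fixed $(i,j)$, the four Gamma arguments satisfy $\sum\pm v=0$, with the sign $+$ in the numerator. Thus $\sum\pm\dot v=0$ and $\sum\pm\rho=0$. It follows that
\[
\sum\pm\dot v^2\psi'(v)=\sum\pm\frac{(\eta_sv+\rho)^2}{v}+O(n^{-2})=\sum\pm\frac{\rho^2}{v}+O(n^{-2})=O(n^{-2})\,.
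\]
The factor $1/u_{ij}$ also contributes $O(n^{-2})$. Summing over $(i,j)$ bounds the second derivative by a constant. By \eqref{eq:overlap}, a long step has overlap at least $c$.
\end{proof}

\begin{prop}\label{pr:seed}
There is an efficient ideal circuit which, for interlacing $\lambda,\mu$ with entries in $[0,N]$, maps $\ket{\lambda,\mu}\otimes1$ to within $\varepsilon$ of $\ket{\lambda,\mu}\otimes(e_{\lambda,\mu}\otimes e_\lambda)$.
\end{prop}

\begin{proof}
Compute the path of Lemma \ref{le:path} reversibly, pad it to a fixed length, and erase it at the end. Since $\hat\varphi_0=1$, it is enough to pass from $\hat\varphi_y$ to $\hat\varphi_{y+\delta}$ for each step. All the dimensions involved are at most $d=(N+n)^{n^2}$. So these functions are bounded by $\sqrt d$ and have Lipschitz constant $2^{\poly}$.

\emph{Correcting the phase.} For $\tau>0$ let $\chi(z)=z/\max(|z|,\tau)$. Let $\zeta$ be obtained from $\varphi_\delta$ by replacing each minor $\Delta$ with $\chi(\Delta)$. Then
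\[
\langle\hat\varphi_{y+\delta},\zeta\hat\varphi_y\rangle=\int|\hat\varphi_{y+\delta}|\,|\hat\varphi_y|\,|\zeta|\,,
\]
and $|\zeta|=1$ unless some minor has modulus below $\tau$. The squared modulus of a minor of a Haar matrix is a product of at most $n$ beta variables with integer parameters between $1$ and $n$. Each of these is below $t$ with probability at most $nt$. The exceptional set therefore has measure at most $2n^3\tau^{2/n}$. For a suitable $\tau=2^{-\poly}$, the scalar product above is real and at least $cn^{-3/2}$.

The function $\zeta$ is computable by repeated squaring and has Lipschitz constant $2^{\poly}$. Hence
\[
U=\begin{pmatrix}\zeta/2&-\sqrt{1-|\zeta|^2/4}\\ \sqrt{1-|\zeta|^2/4}&\bar\zeta/2\end{pmatrix}
\]
is a gate of type (c). With $\psi=\hat\varphi_y\otimes\ket0$ and $\psi'=\hat\varphi_{y+\delta}\otimes\ket0$, we have $cn^{-3/2}\leq\langle\psi',U\psi\rangle\leq\frac12$. It remains to supply the projectors needed for fixed-point amplification.

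\emph{Recognizing $\hat\varphi_x$.} Let $x$ correspond to $(\lambda,\mu)$. The line spanned by $\hat\varphi_x$ is cut out in $L^2(SU(k))$ by four commuting conditions:
\begin{itemize}
\item the type and the weight under $\cR$ are both $\lambda$;
\item the type under the action $\cL$ of $SU(k-1)$ is $\mu$, and the weight under $\cL$ is $(\mu,\sum\lambda_i-\sum\mu_i)$.
\end{itemize}
Indeed, the first two conditions select $V_\lambda\otimes e_\lambda$. The last two select $e_{\lambda,\mu}$, because the branching to $gl_{k-1}$ is multiplicity free. By Corollary \ref{co:type}, these conditions can be tested coherently on $\mathcal H_K$ to error $\varepsilon'$, at cost $\poly(n,\log K,\log(1/\varepsilon'))$.

In the exact amplification, the tests are applied only to combinations of $\psi$, $\psi'$, $U\psi$ and $U^{-1}\psi'$. The coefficients are bounded, since $\langle\psi',U\psi\rangle\leq\frac12$. These four vectors have Lipschitz constant $2^{\poly}$. By \eqref{eq:tail}, they are within $\varepsilon'$ of $\mathcal H_K\otimes\mathbb C^2$ for some $K=2^{\poly}/\varepsilon'^2$. Replacing the exact tests by our circuits one at a time thus costs $O(\varepsilon')$ per test. We conclude by taking $\varepsilon'=\varepsilon/\poly$.
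\end{proof}

\section{The Fourier transform on $SU(n)$}\label{sec:main}

We can now state the main result, with the encoding \eqref{eq:sample}.

\begin{theo}\label{th:main}
For all $n\geq2$, $N\geq2$ and $0<\varepsilon<\frac12$, there are a grid and a quantum circuit $\mathcal F$ with the following property. Let $(c_{PQ})$ be any unit vector indexed by the pairs of GT patterns with a common top row $\lambda$, where $N\geq\lambda_1\geq\dots\geq\lambda_n=0$. Put
\[
f(g)=\sum_{P,Q}c_{PQ}\,\sqrt{d_\lambda}\;\pi_\lambda(g)_{PQ}\,.
\]
Then
\[
\Big\|\,\mathcal F\sum_{P,Q}c_{PQ}\ket{P,Q}\ket0-\sum_z\omega(z)f(g_z)\,\ket z\ket0\,\Big\|\leq\varepsilon\,.
\]
The numbers of qubits and of gates of $\mathcal F$, and the classical time needed to construct it, are polynomial in $n$, $\log N$ and $\log(1/\varepsilon)$. In particular, $\mathcal F^{-1}$ computes the Fourier coefficients of any $f\in\mathcal H_N$ from its samples.
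\end{theo}

\begin{proof}
We build an ideal circuit. Fix the circuits $C_1,\dots,C_n$ of Proposition \ref{pr:raise} with $K=N$, and hence the records $r_\lambda$. The arrows below hold up to an error that can be made $\varepsilon/2^{\poly}$. Qubits in the state $\ket0$ and registers in the state $1$ are omitted.

\emph{From patterns to records.} We construct by induction on $k$ a circuit
\[
\mathcal E_k:\ \ket P\ \longmapsto\ \ket\lambda\otimes r_\lambda(e_P)\,,
\]
for the patterns $P$ with $k$ rows, top row $\lambda$ and entries in $[0,N]$. The circuit $\mathcal E_1$ is the identity. For $k\geq2$, write $P=(\lambda,P')$ and let $\mu$ be the top row of $P'$. Working in the register $L^2(SU(k))$, we perform
\begin{align*}
\ket\lambda\ket{P'}&\longmapsto\ket{\lambda,\mu}\otimes r_\mu(e_{P'})&&\text{by }\mathcal E_{k-1}\,,\\
&\longmapsto\ket{\lambda,\mu}\otimes(e_{\lambda,\mu}\otimes e_\lambda)\otimes r_\mu(e_{P'})&&\text{by Proposition \ref{pr:seed}}\,,\\
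&\longmapsto\ket{\lambda,\mu}\otimes(e_P\otimes e_\lambda)&&\text{by $C_{k-1}^{-1}$ for $\cL$}\,,\\
&\longmapsto\ket\lambda\otimes(e_P\otimes e_\lambda)&&\text{by erasing }\mu\,,\\
&\longmapsto\ket\lambda\otimes(e_\lambda\otimes e_\lambda)\otimes r_\lambda(e_P)&&\text{by $C_k$ for $\cL$}\,,\\
&\longmapsto\ket\lambda\otimes r_\lambda(e_P)&&\text{by undoing Proposition \ref{pr:seed}}\,.
\end{align*}
The third line is \eqref{eq:raise} read backwards, for the intertwiner $e_{P'}\mapsto e_{(\lambda,P')}\otimes e_\lambda$. It is here that we use the independence of the record from the realization.

In the fourth line, Corollary \ref{co:type} for $SU(k-1)$ gives $\mu$ modulo $(1,\dots,1)$. The weight under $\cL$, together with $\lambda$, gives the sum of the $\mu_i$. So $\mu$ can be recomputed, subtracted from its register, and uncomputed. The last line uses $e_\lambda=e_{\lambda,\mu}$ with $\mu=(\lambda_1,\dots,\lambda_{k-1})$.

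The circuit $\mathcal E_k$ calls $\mathcal E_{k-1}$ only once. Sizes and errors therefore add, and $\mathcal E_n$ is efficient.

\emph{From records to matrix elements.} Apply $\mathcal E_n$ to $P$ and to $Q$, and remove one copy of $\lambda$. Then prepare $e_\lambda\otimes e_\lambda$ by Proposition \ref{pr:seed}. The state is now
\[
\ket\lambda\otimes(e_\lambda\otimes e_\lambda)\otimes r_\lambda(e_P)\otimes r_\lambda(e_Q)\,.
\]
Apply $C_n^{-1}$ for $\cL$ with the first record, and $C_n^{-1}$ for $\cR$ with the second. This gives $\ket\lambda\otimes(e_P\otimes e_Q)$. Since $\lambda_n=0$, Corollary \ref{co:type} erases $\lambda$. We have obtained an efficient ideal circuit
\begin{equation}\label{eq:ideal}
\ket{P,Q}\ \longmapsto\ e_P\otimes e_Q=\sqrt{d_\lambda}\;\pi_\lambda(\cdot)_{PQ}\,.
\end{equation}

\emph{Passing to the grid.} The target functions satisfy $\|e_P\otimes e_Q\|_*\leq2^{\poly}$, so Lemma \ref{le:sim} applies. The registers with $k<n$ end in the state $S1$, and we reset them by undoing its preparation. This proves the estimate for basis inputs with error $\varepsilon/2^{\poly}$, and hence for all unit vectors with error $\varepsilon$.
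\end{proof}

\section{Particular examples}\label{sec:examples}

\subsection{Arbitrary irreducible representations}

The following extends the main theorem of \cite{IJJS} from one-row diagrams to all highest weights.

\begin{coro}\label{co:irreps}
There is a circuit of size $\poly(n,\log N,\log(1/\varepsilon))$ which, given $h\in SU(n)$, implements
\[
\ket P\ \longmapsto\ \sum_{P'}\pi_\lambda(h)_{P'P}\,\ket{P'}
\]
to error $\varepsilon$ in operator norm, simultaneously for all $\lambda$ with $N\geq\lambda_1\geq\dots\geq\lambda_n=0$.
\end{coro}

\begin{proof}
By Givens elimination, $h$ is a product of $O(n^2)$ elementary rotations. Since $\|\pi_\lambda(h)-\pi_\lambda(h')\|\leq nN\|h-h'\|$, their angles are needed only to $O(\log(nN/\varepsilon))$ bits. Append to $P$ the highest pattern $Q$ with the same top row. Apply \eqref{eq:ideal}, then $\cL_h$, then the inverse of \eqref{eq:ideal}, and erase $Q$. Lemma \ref{le:sim} gives an ordinary circuit.
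\end{proof}

\subsection{Racah polynomials and the hybrid functions of $sl_3$}

Take $n=3$, and let $h$ be the rotation by a right angle in the plane $(2,3)$. It exchanges two embeddings of $sl_2$. By \cite[Section 5]{CGPV}, its blocks between weight spaces are orthogonal matrices of normalized Racah polynomials. Corollary \ref{co:irreps} applies these matrices at a cost polylogarithmic in their size and in their integer parameters. For a general $h\in SO(3)$, it does the same for the trivariate Krawtchouk--Racah functions of \cite[Section 6]{CGPV}.

\subsection{Free motion on the group}

The Laplacian of $SU(n)$ has eigenvalue $\Phi(\lambda)$ on $e_P\otimes e_Q$. Conjugating the phase $e^{-it\Phi(\lambda)}$ by $\mathcal F$ implements its evolution on the samples of $\mathcal H_N$. The cost is polynomial in $n$, $\log N$, $\log(2+|t|)$ and $\log(1/\varepsilon)$. This is the electric evolution of one link in \cite{KS}, while functions of $g$ are diagonal on the grid.

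\section{Conclusion}

The Fourier transform on $SU(n)$, and with it every irreducible representation, can be implemented at a cost polynomial in the number of bits of the labels. The degree of the polynomial is large and we have not tried to reduce it. The path of Lemma \ref{le:path} is the first place to look for savings. The grid enters only through Lemma \ref{le:grid}, so any other quadrature with the same properties may be used.

We have treated only the special unitary groups. Relation \eqref{eq:casimir} has an analogue for every root system, which suggests that Section \ref{sec:raise} extends to all compact Lie groups. For the orthogonal groups, one would then need a counterpart of Section \ref{sec:minors}. For the symplectic and exceptional groups, the branching has multiplicities, and a suitable orthonormal basis would have to be chosen first.

\end{document}
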